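\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bh}{\mathbb H}
\newcommand{\bz}{\mathbb Z}
\newcommand{\br}{\mathbb R}
\newcommand{\bE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\CH}{\mathrm{CH}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\arcsinh}{arcsinh}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\title{A Gap Between the Hausdorff and Topological Dimensions of a Kleinian Limit Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we ask how close the Hausdorff dimension of the limit set of a convex cocompact Kleinian group can be to its topological dimension $k\geq1$. We show that it is at least $k+\eps$ unless a nonzero class in the $k^{th}$ \v{C}ech cohomology of the limit set has non-elementary stabilizer. The constant $\eps>0$ depends neither on $k$ nor on the dimension of the hyperbolic space. In particular, the gap holds for all Sierpi\'nski and Menger limit sets. In codimension one, when the complementary components have disjoint closures, we show that the gap tends to $1$ as the dimension grows.
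\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma<\Isom(\bh^n)$ be a convex cocompact Kleinian group with limit set $\Lambda$ and domain of discontinuity $\Omega$. We will write $\delta$ for the Hausdorff dimension of $\Lambda$. If $\Lambda$ has topological dimension $k\geq 1$, then $\delta\geq k$, and the case of equality is understood:

\begin{Thm}[Dimension Rigidity, \cite{bowen,yue,bonk,kapovich}]\label{rigidity}
If $\delta=k$, then $\Lambda$ is a round $k$-sphere.
\end{Thm}

This does not say which groups can have $\delta$ \emph{close} to $k$. In $\bh^3$, Canary, Minsky and Taylor \cite{cmt} showed that, for a compact hyperbolizable $3$-manifold with incompressible boundary, the infimum of $\delta$ over its hyperbolic structures is $1$ exactly when the manifold is a generalized book of $I$-bundles. Thus each acylindrical $3$-manifold has a gap above $1$. These results leave open whether a gap persists for higher-dimensional limit sets or in higher-dimensional hyperbolic spaces, and whether it is uniform. We will show that one constant works in all dimensions:

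\begin{Thm}\label{gap}
There is a universal constant $\eps>0$ with the following property. Let $\Gamma<\Isom(\bh^n)$ be convex cocompact and let $k\geq1$ satisfy $\check H^k(\Lambda;\bz)\neq0$. If $\delta<k+\eps$, then some nonzero class in $\check H^k(\Lambda;\bz)$ has non-elementary stabilizer in $\Gamma$.
\end{Thm}

\noindent
The theorem applies when $k$ is the topological dimension of $\Lambda$ (see Theorem \ref{bm}). Classes with large stabilizer have to be allowed, as is shown by uniform lattices in $\Isom(\bh^{k+1})$ and by books of $I$-bundles. The topology of $\Lambda$ often rules them out:

\begin{Cor}\label{menger}
If $\Gamma$ is convex cocompact and $\Lambda$ is homeomorphic to a Sierpi\'nski or Menger compactum of dimension $k\geq1$, then $\delta\geq k+\eps$.
\end{Cor}

\begin{Cor}\label{groups}
Let $\Gamma<\Isom(\bh^n)$ be non-elementary and convex cocompact, with $n$ arbitrary.
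\begin{enumerate}
\item If $\Gamma$ is isomorphic to the fundamental group of a compact hyperbolic $m$-manifold with nonempty totally geodesic boundary, $m\geq3$, then $\delta\geq m-2+\eps$.
\item If $\Gamma$ does not split over a finite or two-ended subgroup and is not virtually a surface group, then $\delta\geq1+\eps$.
\end{enumerate}
\end{Cor}

In codimension one we can find the size of the gap asymptotically. Note that $\delta<n-1$ whenever $\Omega$ is nonempty, so the leading term below is the best possible.

\begin{Thm}\label{codimone}
There is a universal constant $C$ with the following property. Let $\Gamma<\Isom(\bh^n)$ be convex cocompact, $n\geq3$. If $\Omega$ is disconnected and its components have pairwise disjoint closures, then
$$\delta\geq n-1-\frac{C}{\log n}.$$
\end{Thm}

We do not determine the best $\eps$, and the value given by the proof is very small. It cannot exceed $0.306$, since there are convex cocompact acylindrical $3$-manifolds whose limit sets have dimension approaching that of the Apollonian gasket \cite{dsv}. For residual sets of packings of the plane by round disks, the lower bound $1.03$ is due to Larman \cite{larman}; we make no roundness assumption. There is no analogous gap for conformal dimension, as Bourdon and Kleiner \cite{bk} have constructed hyperbolic groups with carpet boundary and conformal dimension arbitrarily close to $1$. Limit sets homeomorphic to the $2$-dimensional Menger compactum have recently been constructed by Ma \cite{ma}.

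To prove Theorem \ref{gap} we decompose the space of planes of codimension $k+1$ according to the way they link $\Lambda$. For a manifold with totally geodesic boundary and $n=k+2$ the planes are geodesics, and the pieces are indexed by orthogeodesics, as in the identities of Basmajian \cite{basmajian} and Bridgeman and Kahn \cite{bridgeman}. In \S3 we show that if stabilizers are elementary, then half of the linking planes are in a restricted position relative to a center attached to their class. In \S4 and \S5 we slice by planes of codimension $k$ and show that, if $\delta-k$ is small, at most a quarter of them can be. Theorem \ref{codimone} is proved independently in \S6.

\section{Kleinian Groups}

We use the hyperboloid model $\bh^n\subset\br^{n,1}$, with points of $S^{n-1}_\infty$ represented by future-pointing null vectors. A discrete group $\Gamma<\Isom(\bh^n)$ is \emph{convex cocompact} if it acts cocompactly on the convex hull $\CH$ of its limit set. We fix a point $o\in\CH$ and a radius $\rho_0$ such that the balls $B(\gamma o,\rho_0)$ cover $\CH$. By Selberg's lemma $\Gamma$ has a torsion-free orientation preserving subgroup of finite index. It has the same limit set, so in proving Theorems \ref{gap} and \ref{codimone} we assume that $\Gamma$ is itself of this kind.

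We will need the following two theorems, in which $\Gamma$ is non-elementary and convex cocompact.

\begin{Thm}[Sullivan, \cite{sullivan79,sullivan87}]\label{sullivan}
The series $\sum_\gamma e^{-td(o,\gamma o)}$ converges for $t>\delta$. If $\delta\geq(n-1)/2$, then the bottom of the spectrum of the Laplacian on $\bh^n/\Gamma$ is $\delta(n-1-\delta)$.
\end{Thm}

\begin{Thm}[Bestvina--Mess, \cite{bm}]\label{bm}
If $\Lambda$ has topological dimension $k$, then $\check H^k(\Lambda;\bz)\neq0$.
\end{Thm}

\section{Planes Linking the Limit Set}

Throughout this section $k\geq1$, $\check H^k(\Lambda;\bz)\neq0$ and $\delta<k+1$. Including $\bh^n$ in a larger hyperbolic space changes neither $\Lambda$ nor $\delta$, so we assume $n\geq k+3$. Set $r=n-k-2\geq1$. Alexander duality identifies $\check H^k(\Lambda;\bz)$ equivariantly with the countable group
$$H=H_r(\Omega;\bz).$$

\subsection{Frames and Labels}

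A \emph{frame} is an orthonormal tuple $F=(e_0,\dots,e_k)$ of spacelike vectors. It determines two oriented planes
$$P=\bh^n\cap\{e_0,\dots,e_k\}^\perp\ \subset\ W=\bh^n\cap\{e_1,\dots,e_k\}^\perp.$$
We call $W$ a \emph{slice}, and regard it as carrying the tuple $(e_1,\dots,e_k)$. The space of frames has an isometry invariant measure $dF$. It is the product of an invariant measure $dW$ on slices with an invariant measure on the hyperplanes $P$ of $W$. It is also preserved by the action of $SO(k+1)$ that rotates a frame within its span.

The next lemma combines orbit counting with the size of a shadow (compare \cite[\S3]{vlamis}).

\begin{Lem}\label{shadow}
For almost every frame, $\partial P\cap\Lambda=\emptyset$. If $s>\delta-k$, then for almost every slice
$$\sum_{\gamma\,:\ d(\gamma o,W)\leq\rho_0}e^{-sd(o,\gamma o)}<\infty.$$
\end{Lem}

\begin{proof}
Fix $\rho\geq\rho_0$. If a plane of codimension $j$ meets $B(o,\rho)$, then the proportion of the sphere of radius $t$ about $o$ lying within $\rho$ of it is $O(e^{-jt})$. By invariance under rotations about $o$, the planes of codimension $j$ meeting both $B(o,\rho)$ and $B(\gamma o,\rho)$ have measure $O(e^{-jd(o,\gamma o)})$.

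Taking $j=k$ and summing with Theorem \ref{sullivan} gives the second claim. Taking $j=k+1$ shows that almost every $P$ meets only finitely many of the balls $B(\gamma o,\rho)$, for each $\rho$. Such a plane contains no ray ending in $\Lambda$.
\end{proof}

\begin{Def}
If $\partial P\cap\Lambda=\emptyset$, the \emph{label} $c(F)\in H$ is the class of the oriented $r$-sphere $\partial P$. The frame is \emph{essential} if $c(F)\neq0$. We write $\mathcal E$ for the set of essential frames, and $\mathcal X$ for the set of frames with $\partial P\cap\Lambda=\emptyset$ and $P\cap\CH\neq\emptyset$.
\end{Def}

Labels are locally constant, $\Gamma$-equivariant and $SO(k+1)$-invariant. If $P$ misses $\CH$ and $\partial P$ misses $\Lambda$, then a hyperplane separates $P$ from $\CH$, and $\partial P$ lies in a round ball in $\Omega$. Hence $\mathcal E\subset\mathcal X$.

\begin{Lem}\label{positive}
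The set $\mathcal E$ has positive measure.
\end{Lem}

\begin{proof}
As $\mathcal E$ is open, it is enough to find one round $r$-sphere in $\Omega$ with nonzero class. Write $S^{n-1}_\infty=\br^{n-1}\cup\{\infty\}$ with $\infty\in\Omega$. Represent a nonzero class of $H$ by a polyhedral cycle in $\br^{n-1}\setminus\Lambda$, and write it as the boundary of an integer combination of nondegenerate $(r+1)$-simplices of $\br^{n-1}$.

The simplices have codimension $k$, and $\Lambda$ has zero $(k+1)$-dimensional measure. By the coarea inequality \cite[2.10.25]{federer}, after almost any small translation $\Lambda$ misses their boundaries and meets each of them in a set of length zero. One of the simplices, $\Delta$, has $[\partial\Delta]\neq0$ in $H$.

Cover $\Lambda\cap\Delta$ by finitely many open round balls of $\Delta$ with very small total radius. As in Cartan's lemma, whenever two closures meet, replace the two balls by one that contains both, without increasing the total radius. We end with disjoint closed balls in the interior of $\Delta$ whose interiors cover $\Lambda\cap\Delta$. The sum of their boundaries is homologous to $\partial\Delta$ in $\Omega$, so one of them has nonzero class.
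\end{proof}

A \emph{cutoff} is a measurable function $\chi\geq0$ on $\mathcal X$ with $\sum_\gamma\chi(\gamma F)=1$ almost everywhere. For a $\Gamma$-invariant set $\mathcal A\subset\mathcal X$ define
$$|\mathcal A|=\int_{\mathcal A}\chi\,dF.$$
This does not depend on the cutoff: given two of them, insert $\sum_\gamma\chi'(\gamma F)$ into the integral and change variables. (This is the mass transport principle; see \cite{blps}.) In particular $|\cdot|$ is $SO(k+1)$-invariant.

A plane of $\mathcal X$ meets a finite, nonzero number of the balls $B(\gamma o,\rho_0)$. Dividing the indicator of $\{P\cap B(o,\rho_0)\neq\emptyset\}$ by this number gives an integrable cutoff. Therefore
\begin{equation}\label{finite}
0<|\mathcal E|\leq|\mathcal X|<\infty.
\end{equation}

\subsection{Centers}

Suppose now that every nonzero $c\in H$ has elementary stabilizer. The stabilizer of the pair $\{c,-c\}$ is then trivial or infinite cyclic, so it fixes a point of $\bh^n\cup S^{n-1}_\infty$. Working one orbit at a time, we obtain \emph{centers} $o_c\in\bh^n\cup S^{n-1}_\infty$ with $o_{-c}=o_c$ and $o_{\gamma c}=\gamma o_c$. Represent each center by a timelike or null vector, and set
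$$A_c(W)=\Big(\frac1k\sum_{i=1}^k\ip{e_i}{o_c}^2\Big)^{1/2}.$$
For $K>1$ let $\mathcal T$ be the set of essential frames whose label $c$ satisfies
\begin{equation}\label{test}
K^{-1}A_c(W)\leq|\ip{e_0}{o_c}|\leq KA_c(W).
\end{equation}
This condition does not depend on the representing vector, so $\mathcal T$ is $\Gamma$-invariant.

\begin{Lem}\label{half}
There is a universal $K$ such that $|\mathcal T|\geq\frac12|\mathcal E|$.
\end{Lem}

\begin{proof}
As $H$ is countable, the vector $(\ip{e_i}{o_{c(F)}})_{i=0}^k$ is nonzero for almost every essential $F$. Rotate $F$ by a random element of $SO(k+1)$. The label does not change, and the direction of this vector becomes uniform on $S^k$. Hence $\ip{e_0}{o_c}/A_c(W)$ has Student's distribution with $k$ degrees of freedom. These distributions have no atoms and converge to the normal distribution as $k\to\infty$. So one value of $K$ gives \eqref{test} probability at least $\frac12$ for every $k\geq1$. The lemma follows from the $SO(k+1)$-invariance of $|\cdot|$.
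\end{proof}

\noindent
We fix this $K$ for the rest of the paper.

\section{Hyperplanes in a Slice}

This section takes place in a single hyperbolic space $W=\bh^N$ with $N\geq3$, and no group is involved. No constant will depend on $N$. We denote a hyperplane by a unit normal $e$. Let $\nu$ be the invariant measure on unoriented hyperplanes, normalized so that those crossing a segment of length $\ell$ have measure $\ell$. We are given the following data.

\begin{itemize}
\item A compact set $Z\subset\partial W$ that is missed by the boundary of almost every hyperplane, and a \emph{charge} $q$. This is a finitely additive function from the clopen subsets of $Z$ to an abelian group, with $q(Z)=0$. The \emph{label} of a hyperplane is the charge on either side of it, defined up to sign. Let $E$ be the set of hyperplanes with nonzero label.

\item For each nonzero label $\pm c$, a timelike vector $x_c$ and a number $a_c>0$. We say that $e$ \emph{passes the test for $c$} if $a_c\leq|\ip e{x_c}|\leq K^2a_c$. Let $T\subset E$ consist of the hyperplanes that pass the test for their own label.

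\item A number $s>0$ and a nonzero measure $\mu$ on the cone of null vectors such that $\int|\ip y\eta|^{-s}d\mu(\eta)<\infty$ for $y\in W$.

\item A null vector $\xi$ whose direction is not in $Z$ and has $\mu$-measure zero.
\end{itemize}

For $v$ either a point or a hyperplane, define its \emph{weight} by
\begin{equation}\label{weight}
w(v)=\frac{|\ip v\xi|^{-s}}{\int|\ip v\eta|^{-s}\,d\mu(\eta)}.
\end{equation}
On points, $\log w$ is $2s$-Lipschitz. The goal of this section is the following:

\begin{Prop}\label{slice}
There is a universal $s_0\in(0,\frac1{1000}]$ such that, if $s\leq s_0$ and the hyperplanes separating $Z$ have finite $w\,d\nu$-measure, then
$$\int_Tw\,d\nu\leq\frac14\int_Ew\,d\nu.$$
\end{Prop}

\subsection{Hyperplanes Crossing a Geodesic}

Let $y(t)$ be a unit speed geodesic, with its tangent spaces $T_{y(t)}W$ identified by parallel transport. Let $G$ be a random vector in $T_{y(t)}W$ with density $\sqrt{\pi/2}\,|G_0|$ with respect to the standard Gaussian measure, where $G_0=\ip G{y'}$. By the Crofton formula \cite{santalo}, on the hyperplanes crossing the geodesic $\nu$ is the product of $dt$ with the law of $e=G/|G|$. We write $\bE$ for the expectation over $G$. By Cauchy--Schwarz, $\bE|f|$ is at most twice the Gaussian $L^2$-norm of $f$.

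\begin{Lem}\label{crofton}
Let $y=y(t)$.
\begin{enumerate}
\item If $s$ is below a universal constant, then $\varrho=w(e)/w(y)$ satisfies $\bE\varrho^2\leq2$ and $\bE\varrho^{-1}\leq2$. In particular $\bE\varrho\geq\frac12$.
\item If two points of $W\cup\partial W$ subtend an angle $\omega$ at $y$, then $e$ separates them with probability at most $2\sqrt\omega$.
\item The hyperplanes that cross the geodesic and pass the test for a given $c$ have measure at most $\tau=2\log(3K^2)+6$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Let $X_\eta$ be the component of $G$ in the direction pointing from $y$ to $\eta$. Then $\ip G\eta=|\ip y\eta|X_\eta$, so
$$\varrho=\frac{|X_\xi|^{-s}}{\int|X_\eta|^{-s}\,d\mu_y(\eta)}$$
for a probability measure $\mu_y$. Under the Gaussian measure each $X_\eta$ is standard normal. Hence $\bE|X_\eta|^{\pm1/4}\leq C_0$ for a universal $C_0$, and $\bE|X_\eta|^p\leq C_0^{4|p|}$ for $|p|\leq\frac14$. Jensen's inequality gives $\varrho^2\leq|X_\xi|^{-2s}\int|X_\eta|^{2s}d\mu_y$. By Cauchy--Schwarz, $\bE\varrho^2\leq C_0^{16s}$ and $\bE\varrho^{-1}\leq C_0^{8s}$.

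(2) The Gaussian probability of this event is $\omega/\pi$.

(3) Write $x_c=b\,y(t_0)+x_\perp$ with $x_\perp$ orthogonal to the plane of the geodesic. As $x_c$ is timelike, $|b|>|x_\perp|$. For fixed $G$ we have
$$|\ip e{x_c}|=\frac{|b\,G_0|}{|G|}\,\big|\sinh(t-t_0)+\beta\big|,\qquad|\beta|=\frac{|\ip G{x_\perp}|}{|b\,G_0|},$$
and $\bE|\beta|\leq1$. The times with $|\sinh(t-t_0)|\leq2|\beta|+1$ form an interval of length at most $4|\beta|+2$. At all other times $|\sinh(t-t_0)+\beta|$ lies between $\frac12$ and $\frac32$ times $|\sinh(t-t_0)|$. There the test confines $|\sinh(t-t_0)|$ to an interval whose endpoints have ratio $3K^2$, and these times have total length at most $2\log(3K^2)$. Now average over $G$.
\end{proof}

From now on $s\leq\frac1{1000}$ and part (1) holds. Let $\sigma$ be a segment with an endpoint at $v$, and let $A$ be a set of hyperplanes crossing $\sigma$. By part (1) and Cauchy--Schwarz,
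\begin{align}
\int_Aw\,d\nu&\leq3\,w(v)\,\nu(A)^{1/2}&&\text{if $\sigma$ has length at most $2$,}\label{upper}\\
\int_Aw\,d\nu&\geq\tfrac14w(v)&&\text{if $\sigma$ has length $1$ and $\nu(A)\geq\tfrac{99}{100}$.}\label{lower}
\end{align}

\subsection{Strands}

We first reduce to finite $Z$. The set $Z$ is totally disconnected. Partition it into finitely many small clopen sets, and move the charge of each set to one of its points. As the mesh tends to zero, the label of almost every hyperplane is eventually unchanged, and only hyperplanes separating $Z$ ever receive a nonzero label. By dominated convergence, it is enough to prove Proposition \ref{slice} when $Z$ is finite and each of its points has nonzero charge. We may assume $Z\neq\emptyset$, so that $|Z|\geq2$.

Pass to the upper half space with $\xi$ at infinity. For a suitable measure $\bar\mu$ on $\br^{N-1}$, equation \eqref{weight} reads
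$$\frac1{w(z,h)}=U(z,h):=\int(h^2+|z-u|^2)^{-s}\,d\bar\mu(u).$$
In particular, $w$ decreases as we move down a vertical line.

Set $h_j=e^{-j}$. We define $h_j$-separated sets $Y_j\subset Z$, carrying nonzero charges $q_j$, by downward induction on $j$. For large $j$ let $Y_j=Z$ and $q_j=q$. Given $Y_j$, choose a maximal $h_{j-1}$-separated subset. Let $p_j$ fix this subset and send every other point of $Y_j$ to a point of it at distance less than $h_{j-1}$. Let $q_{j-1}$ be the push-forward of $q_j$ by $p_j$, and let $Y_{j-1}$ be its support. Then $Y_{j-1}\subset Y_j$. As $q(Z)=0$, the set $Y_j$ is empty for very negative $j$.

\begin{Def}
A \emph{vertex} is a point $v=(z,h_j)$ with $z\in Y_j$. Its \emph{charge} is $q(v)=q_j(z)$, and its \emph{edge} $\sigma_v$ is the geodesic segment from $v$ to $(p_j(z),h_{j-1})$. The vertices above a given $z\in Z$ form a \emph{strand}, whose highest vertex is its \emph{birth}. We set $L=\sum_vw(v)$.
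\end{Def}

Every edge has length at most $2$. If $v$ is not a birth, then $\sigma_v$ is vertical of length $1$. Notice also that the charge along a strand changes only where $p_j$ moves another point onto it. This produces a birth within distance $3$.

\begin{Lem}\label{strands}
\begin{enumerate}
\item Almost every hyperplane in $E$ crosses an edge. If a hyperplane crosses $\sigma_v$ and no other edge, then its label is $\pm q(v)$.
\item $L<\infty$.
\item Let $v$ be a vertex and $t\geq1$ an integer. Of the strands meeting $B(v,t)$, all but at most one have their birth in $B(v,3t)$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Fix a side of the hyperplane, and let $S_j$ be the total charge of the vertices of height $h_j$ on that side. Then $S_j$ is the label for large $j$ and is zero for very negative $j$. The difference $S_j-S_{j-1}$ is a sum of terms $\pm q(v)$, one for each vertex $v$ of height $h_j$ whose edge is crossed.

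(2) Let $v=(z,h_j)$ with $j$ large. Seen from $\sigma_v$, the other points of $Z$ are close to $\xi$. By Lemma \ref{crofton}(2), the hyperplanes that cross $\sigma_v$ and separate $z$ from $\xi$ and from the rest of $Z$ have measure at least $\frac{99}{100}$. These families are disjoint for different $v$. The claim follows from \eqref{lower} and the finiteness hypothesis.

(3) Let $v=(z,h_j)$. The strands in question lie above points within $h_j\sinh t<\frac12h_{j-t}$ of $z$, so at most one of these points is in $Y_{j-t}$. Each of the other strands is born below height $h_{j-t}$, and so within $2t$ of its vertices in $B(v,t)$.
\end{proof}

\subsection{Crowded Vertices}

For a birth $b=(z,h)$, let $\lambda(b)$ be the depth at which the weight has halved, that is, $U(z,he^{-\lambda(b)})=2U(z,h)$. It exists because $L<\infty$, and the Lipschitz bound gives $\lambda(b)\geq1/(3s)$. The strand of $b$ has total weight at least $\frac12\lambda(b)w(b)$. Summing over births,
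\begin{equation}\label{births}
\sum_b\lambda(b)w(b)\leq2L\qquad\text{and}\qquad\sum_bw(b)\leq6sL.
\end{equation}
So births are rare. To make the estimates independent of $N$, we also need to control large clusters of births.

\begin{Lem}\label{heavy}
A ball of radius $\rho$ contains at most $3(2\rho+1)e^{2sS+6s\rho}$ births with $\lambda(b)\leq S$.
\end{Lem}

\begin{proof}
Let $b=(z,h)$ be such a birth, and let $D_z\subset\br^{N-1}$ be the open disk of radius $h/2$ about $z$. When the height drops from $h$ to $he^{-\lambda(b)}$, the contribution to $U$ from outside $D_z$ grows by a factor of at most $5^s\leq\frac32$. As $U$ doubles,
$$\bar\mu(D_z)\,h^{-2s}e^{2sS}\geq\tfrac12U(z,h).$$
Suppose there are $m$ such births at the same height $h$ in the ball, and let $(z_0,h)$ be one of them. Their disks are disjoint. For each of them $|z-z_0|\leq he^\rho$ and $U(z,h)\geq e^{-4s\rho}U(z_0,h)$. Therefore
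$$U(z_0,h)\geq\sum_z\bar\mu(D_z)\,(4h^2e^{2\rho})^{-s}\geq\tfrac12\,m\,4^{-s}e^{-2sS-6s\rho}\,U(z_0,h).$$
This gives $m\leq3e^{2sS+6s\rho}$, and the ball contains vertices of at most $2\rho+1$ heights.
\end{proof}

Fix an integer $R\geq10$. We say that a vertex $v$ is \emph{crowded} if, for some integer $t\geq3R$, the ball $B(v,t)$ contains at least $e^{(t-3R)/15}$ births.

\begin{Lem}\label{crowded}
The crowded vertices have total weight at most $C_R\,sL$, where $C_R$ depends only on $R$.
\end{Lem}

\begin{proof}
For each crowded vertex $v$ fix a radius $t$ as in the definition, and let $b$ be the birth of its own strand. We say that $v$ is of the first kind if $d(v,b)\leq4t$ and $t\leq100s\lambda(b)$. The strand of $b$ has at most $400s\lambda(b)+1\leq403s\lambda(b)$ vertices of the first kind, each of weight at most $w(b)$. By \eqref{births}, these vertices have total weight at most $806sL$.

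Let every other crowded vertex $v$ divide its weight equally among the births in $B(v,t)$. Such a birth $b'$ receives at most $e^{2st}e^{-(t-3R)/15}w(b')$ from $v$. We count the strands from which $b'$ can receive weight at a given radius $t$.
\begin{itemize}
\item If $d(v,b)>4t$, then $d(b',b)>3t$. By Lemma \ref{strands}(3) this accounts for at most one strand.
\item Otherwise $b\in B(b',5t)$ and $\lambda(b)<t/(100s)$. By Lemma \ref{heavy} this accounts for at most $3(10t+1)e^{t/50+30st}$ strands.
\end{itemize}
Each strand has at most $2t+1$ vertices in $B(b',t)$. So $b'$ receives in all at most
$$w(b')\sum_{t\geq3R}(2t+1)\big(1+3(10t+1)e^{t/50+30st}\big)e^{2st}e^{-(t-3R)/15}.$$
As $\frac1{50}+\frac{32}{1000}<\frac1{15}$, the series is bounded in terms of $R$ alone. Now sum over $b'$ using \eqref{births}.
\end{proof}

\subsection{Proof of Proposition \ref{slice}}

\begin{proof}
Let $v$ be an uncrowded vertex. There is no birth in $B(v,3R)$. By Lemma \ref{strands}(3), the ball $B(v,R)$ meets only the strand of $v$, and for integers $t\geq R$ the ball $B(v,t)$ meets at most $1+e^{(t-R)/5}$ strands.

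The edges of the vertices in $B(v,R)$ lie on one vertical line, so a hyperplane crossing $\sigma_v$ crosses none of the others. If $t<d(v,v')\leq t+1$ with $t\geq R$, then $\sigma_{v'}$ subtends an angle $O(e^{-t})$ at each point of $\sigma_v$. By Lemma \ref{crofton}(2), the hyperplanes crossing both $\sigma_v$ and another edge have measure at most
$$\theta_R=C\sum_{t\geq R}(2t+3)\big(1+e^{(t+1-R)/5}\big)e^{-t/2},$$
with $C$ universal. Note that $\theta_R\to0$ as $R\to\infty$.

Suppose $\theta_R\leq\frac1{100}$ and $C_Rs\leq\frac12$. The hyperplanes that cross only $\sigma_v$ lie in $E$, and these families are disjoint for different $v$. By \eqref{lower} and Lemma \ref{crowded},
\begin{equation}\label{Ebig}
\int_Ew\,d\nu\geq\frac14\sum_{v\text{ uncrowded}}w(v)\geq\frac L8.
\end{equation}

We now turn to $T$. For uncrowded $v$, let $\pi_v$ be the measure of the hyperplanes that cross $\sigma_v$ and pass the test for $q(v)$. Divide each strand into maximal runs of consecutive vertices with the same charge. By Lemma \ref{crofton}(3), the sum of the $\pi_v$ over a run is at most $\tau$. The run of an uncrowded vertex $v$ contains the $R$ vertices below $v$. So if $e^{2sR}\leq2$, then $w(v)$ is at most $2/R$ times the weight of its run. It follows that
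$$\sum_{v\text{ uncrowded}}w(v)\pi_v\leq\frac{2\tau}RL.$$

By Lemma \ref{strands}(1), almost every hyperplane in $T$ does one of three things. It crosses the edge of a crowded vertex; or it crosses the edge of an uncrowded vertex and a second edge; or it is counted in some $\pi_v$. Applying \eqref{upper} in each case, and Cauchy--Schwarz in the last,
$$\int_Tw\,d\nu\leq\Big(5C_Rs+3\sqrt{\theta_R}+3\sqrt{2\tau/R}\Big)L.$$
Choose $R$ so that the last two terms add up to at most $\frac1{64}$. Then choose $s_0$ so that $5C_Rs_0\leq\frac1{64}$ and the earlier conditions on $s$ hold. The right side is now at most $L/32$, and \eqref{Ebig} finishes the proof.
\end{proof}

\section{The Gap}

\subsection{Proof of Theorem \ref{gap}}

We recall the statement, with $\eps=s_0$.

\medskip\noindent
{\bf Theorem \ref{gap}.} {\it Let $\Gamma<\Isom(\bh^n)$ be convex cocompact and let $k\geq1$ satisfy $\check H^k(\Lambda;\bz)\neq0$. If $\delta<k+\eps$, then some nonzero class in $\check H^k(\Lambda;\bz)$ has non-elementary stabilizer in $\Gamma$.}

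\begin{proof}
Suppose that $\delta<k+\eps$ and that all of these stabilizers are elementary. We use the notation of \S3, and set $s=\eps$ and $N=n-k\geq3$. We will build the data of \S4 on almost every slice $W$ that meets $\CH$.

Let $Z=\Lambda\cap\partial W$. By Lemma \ref{shadow}, almost every hyperplane of $W$ misses $Z$ at infinity; in particular $Z$ has measure zero in $\partial W$. As $\partial W$ is an oriented $(r+1)$-sphere, duality identifies $H_{r+1}(\partial W,\partial W\setminus Z)$ with the locally constant integer functions on $Z$. The composition
$$H_{r+1}(\partial W,\partial W\setminus Z)\longrightarrow H_r(\partial W\setminus Z)\longrightarrow H_r(\Omega)=H$$
defines a charge $q$ with $q(Z)=0$. The label of the hyperplane $P\subset W$ is then $\pm c(F)$.

For almost every $W$, all of the numbers $A_c(W)$ are positive. Let $a_c=A_c(W)/K$, and let $x_c$ be the orthogonal projection of $o_c$ to the span of $W$, which is timelike. With these choices $F\in\mathcal E$ if and only if $e_0\in E$, and $F\in\mathcal T$ if and only if $e_0\in T$.

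Next we define the measure. Given $x\in\bh^n$ with $d(x,W)\leq\rho_0$, let $x'$ be the nearest point of $W$. Let $\mu_{W,x}$ be the uniform probability measure on the sphere of null vectors $\eta$ in the span of $W$ with $\ip{x'}\eta=-1$. Set $\mu_{W,x}=0$ if $d(x,W)>\rho_0$, and let
$$\mu_W=\sum_{\gamma\in\Gamma}\mu_{W,\gamma o}.$$
This measure is nonzero and gives no mass to any single direction. If $y\in W$ and $d(y,x')=t$, then
$$\int|\ip y\eta|^{-s}d\mu_{W,x}(\eta)=\int_{S^{N-1}}(\cosh t-\sinh t\cos\alpha)^{-s}=O(e^{-st}),$$
where $\alpha$ is the polar angle and the sphere has unit mass. Since $s>\delta-k$, Lemma \ref{shadow} shows that $\int|\ip y\eta|^{-s}d\mu_W<\infty$ for almost every $W$.

Let $w_{W,\xi}$ be the weight \eqref{weight} defined by $\mu_W$ and $\xi$. By Lemma \ref{crofton}(1), its denominator is finite for almost every hyperplane. On $\mathcal X$ define
$$\chi(F)=\int w_{W,\xi}(e_0)\,d\mu_{W,o}(\xi).$$
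We have $\chi(\gamma^{-1}F)=\int w_{W,\xi}(e_0)\,d\mu_{W,\gamma o}(\xi)$, and these numbers add up to $1$. So $\chi$ is a cutoff, and for every invariant set $\mathcal A\subset\mathcal X$
\begin{equation}\label{unfold}
|\mathcal A|=\int dW\int d\mu_{W,o}(\xi)\int_{\{e_0\,:\,F\in\mathcal A\}}w_{W,\xi}\,d\nu,
\end{equation}
after normalizing $dW$ suitably.

A hyperplane of $W$ that separates $Z$ meets $\CH$. Taking $\mathcal A=\mathcal X$ in \eqref{unfold} and using \eqref{finite}, we see that the finiteness hypothesis of Proposition \ref{slice} holds for almost every pair $(W,\xi)$. Also $\xi\notin Z$ almost surely. Integrating the proposition gives $|\mathcal T|\leq\frac14|\mathcal E|$. This contradicts Lemma \ref{half} and \eqref{finite}.
\end{proof}

\subsection{Sierpi\'nski and Menger Limit Sets}

A \emph{Sierpi\'nski compactum} of dimension $k$ is the complement in $S^{k+1}$ of a dense union of tame open balls, whose closures are disjoint and whose diameters tend to zero. For the Menger compacta see \cite{bestvina}. We will use that their points are Z-sets: for each point, the identity is a uniform limit of self-maps that omit it.

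\begin{proof}[Proof of Corollary \ref{menger}]
Suppose $\delta<k+\eps$. By Theorems \ref{bm} and \ref{gap}, some loxodromic $\gamma$ fixes a nonzero class $c\in\check H^k(\Lambda;\bz)$. By the continuity of \v{C}ech cohomology, $c$ vanishes on a closed neighborhood of the attracting fixed point. Let $\zeta$ be the repelling fixed point. Every compact subset of $\Lambda\setminus\{\zeta\}$ is carried into this neighborhood by a power of $\gamma$. Hence $c$ vanishes on all such subsets.

In the Menger case, take $f\colon\Lambda\to\Lambda\setminus\{\zeta\}$ close to the identity. As $c$ is pulled back from a polyhedral neighborhood of $\Lambda$, we have $c=f^*c=0$, a contradiction.

In the Sierpi\'nski case, identify $\Lambda$ with its model in $S^{k+1}$. By Alexander duality, $c$ is a finite combination $\sum a_D[D]$ of complementary balls with $\sum a_D=0$. At least two coefficients are nonzero, so $a_D\neq0$ for some $D$ with $\zeta\notin\overline D$. The restriction of $c$ to $\partial D$ is $\pm a_D$ times the generator, which is again a contradiction.
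\end{proof}

\begin{proof}[Proof of Corollary \ref{groups}]
The limit set is homeomorphic to the Gromov boundary of $\Gamma$. In case (1) this is a Sierpi\'nski compactum of dimension $m-2$. In case (2) the group is one-ended, so $\Lambda$ has dimension at least $1$. If the dimension is at least $2$, then $\delta\geq2$. If it is $1$, then by Kapovich and Kleiner \cite[Theorem 1]{kk} the limit set is a Sierpi\'nski carpet, a Menger curve or a circle, and in the last case $\Gamma$ is virtually a surface group. Now apply Corollary \ref{menger}.
\end{proof}

\section{Codimension One}

In this section $\Gamma$ satisfies the hypotheses of Theorem \ref{codimone}, and $M=\bh^n/\Gamma$. As in \cite{cmt}, we bound $\delta$ from below by bounding the bottom of the spectrum from above.

\subsection{Harmonic Measures of the Components}

Let $D_1,D_2,\dots$ be the components of $\Omega$, and let $p_i(x)$ be the visual measure of $D_i$ seen from $x$. The $p_i$ are harmonic and nonconstant, $\Gamma$ permutes them, and $\sum p_i\leq1$. A point far from $\CH$ sees a round ball in $\Omega$ with visual measure close to $1$. So $\max p_i\to1$ at infinity in $M$.

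\begin{Lem}\label{gradient}
$|\nabla p_i|^2\leq2(n-1)\,p_i^2\log(1/p_i)$.
\end{Lem}

\begin{proof}
Differentiating the Poisson kernel gives $\nabla p_i=(n-1)p_i\,\bar u$, where $\bar u$ is the mean of the unit vectors $u$ pointing to $D_i$. For a vector $v$, the mean of $e^{\ip uv}$ over the whole unit sphere is at most $e^{|v|^2/2n}$. By Jensen's inequality, $\ip{\bar u}v\leq\log(1/p_i)+|v|^2/2n$. Taking $v=n\bar u$ gives $|\bar u|^2\leq\frac2n\log(1/p_i)$.
\end{proof}

\begin{Lem}\label{flux}
There is $J\in(0,\infty)$ such that, for $0<a<b<1$,
$$\int_M\sum_i\mathbf 1_{\{a<p_i<b\}}|\nabla p_i|^2=J(b-a).$$
\end{Lem}

\begin{proof}
Let $\psi$ be smooth with compact support in $(0,1)$. The sum $\sum\psi(p_i)|\nabla p_i|^2$ is locally finite and has compact support in $M$. If $\int\psi=0$, then $\psi$ has a compactly supported primitive $\Psi$, and this sum is the divergence of the compactly supported field $\sum\Psi(p_i)\nabla p_i$. So its integral over $M$ is a fixed multiple of $\int\psi$. The multiple is positive because the $p_i$ are nonconstant.
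\end{proof}

The next lemma is where the disjointness of the closures is used.

\begin{Lem}\label{pairs}
For $0<a<1$,
$$\int_M\#\{(i,j):i\neq j,\ p_i\geq a,\ p_j\geq\tfrac12\}\leq\frac{128\,J}{a(n-1)^2}.$$
\end{Lem}

\begin{proof}
Let $\alpha$ be $0$ on $[0,\frac12]$, equal to $1$ on $[1,\infty)$, and linear in between. For $i\neq j$ set $u_{ij}=\alpha(p_i/a)\,\alpha(2p_j)$. As $\overline{D_i}\cap\overline{D_j}=\emptyset$, the function $u_{ij}$ has compact support in $\bh^n$. In particular, if it is not zero, then the pair $(i,j)$ has trivial stabilizer. The bottom of the spectrum of $\bh^n$ is $(n-1)^2/4$ \cite{mckean}, so summing over orbits of pairs gives
$$\int_M\sum_{i\neq j}u_{ij}^2\leq\frac4{(n-1)^2}\int_M\sum_{i\neq j}|\nabla u_{ij}|^2.$$
Almost everywhere we have
$$|\nabla u_{ij}|^2\leq\frac8{a^2}\,\mathbf 1_{\{a/2<p_i<a,\ p_j>1/4\}}|\nabla p_i|^2+32\cdot\mathbf 1_{\{1/4<p_j<1/2,\ p_i>a/2\}}|\nabla p_j|^2.$$
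At each point at most $4$ indices have $p_j>\frac14$, and at most $2/a$ have $p_i>\frac a2$. By Lemma \ref{flux}, the last integral is at most $32J/a$.
\end{proof}

\subsection{Proof of Theorem \ref{codimone}}

\mbox{}

\medskip\noindent
{\bf Theorem \ref{codimone}.} {\it Let $\Gamma<\Isom(\bh^n)$ be convex cocompact, $n\geq3$. If $\Omega$ is disconnected and its components have pairwise disjoint closures, then $\delta\geq n-1-C/\log n$.}

\begin{proof}
Let $M_0\subset M$ be the set where $\max p_j<\frac12$. Let $a=2^{-m}$, where $m$ is an integer with $2\leq m\leq(n-1)/1536$. Where $a<p_i<2a$, Lemma \ref{gradient} gives
$$|\nabla p_i|^2\leq3(n-1)\,m\,a\,p_i\leq6(n-1)\,m\,a^2.$$
By Lemma \ref{flux}, the integral of $\sum_i\mathbf 1_{\{a<p_i<2a\}}|\nabla p_i|^2$ over $M$ is $aJ$. By Lemma \ref{pairs}, the part of it outside $M_0$ is at most $768\,m\,aJ/(n-1)\leq aJ/2$. Hence
$$\int_{M_0}\sum_ip_i\,\mathbf 1_{\{a<p_i<2a\}}\geq\frac J{6(n-1)m}.$$
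Let $S_n$ be the sum of $1/m$ over the allowed values of $m$. Summing over these values and using $\sum p_i\leq1$, we find
$$\Vol(M_0)\geq\frac{J\,S_n}{6(n-1)}.$$

Now let $f=\beta(\max p_i)$, where $\beta$ is $1$ on $[0,\frac12]$, is $0$ on $[\frac34,1]$, and is linear in between. Then $f$ is Lipschitz with compact support in $M$, and $\int f^2\geq\Vol(M_0)$. By Lemma \ref{flux}, $\int|\nabla f|^2\leq4J$. As $\Lambda$ separates $S^{n-1}_\infty$, we have $\delta\geq n-2\geq(n-1)/2$. When $S_n>0$, Theorem \ref{sullivan} now gives
$$\delta(n-1-\delta)\leq\frac{24(n-1)}{S_n},\qquad\text{so}\qquad n-1-\delta\leq\frac{48}{S_n}.$$
Since $S_n=\log n+O(1)$, this proves the theorem for large $n$. The remaining values of $n$ are covered by $\delta\geq n-2$, after enlarging $C$.
\end{proof}

\footnotesize
\begin{thebibliography}{99}

\bibitem{basmajian} A. Basmajian, \emph{The orthogonal spectrum of a hyperbolic manifold}, Amer. J. Math. 115 (1993).

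\bibitem{blps} I. Benjamini, R. Lyons, Y. Peres, O. Schramm, \emph{Group-invariant percolation on graphs}, Geom. Funct. Anal. 9 (1999).

\bibitem{bestvina} M. Bestvina, \emph{Characterizing $k$-dimensional universal Menger compacta}, Mem. Amer. Math. Soc. 71 (1988).

\bibitem{bm} M. Bestvina, G. Mess, \emph{The boundary of negatively curved groups}, J. Amer. Math. Soc. 4 (1991).

\bibitem{bonk} M. Bonk, B. Kleiner, \emph{Rigidity for quasi-M\"obius group actions}, J. Differential Geom. 61 (2002).

\bibitem{bk} M. Bourdon, B. Kleiner, \emph{Some applications of $\ell_p$-cohomology to boundaries of Gromov hyperbolic spaces}, Groups Geom. Dyn. 9 (2015).

\bibitem{bowen} R. Bowen, \emph{Hausdorff dimension of quasi-circles}, Publ. Math. IH\'ES 50 (1979).

\bibitem{bridgeman} M. Bridgeman, J. Kahn, \emph{Hyperbolic volume of manifolds with geodesic boundary and orthospectra}, Geom. Funct. Anal. 20 (2010).

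\bibitem{cmt} R. Canary, Y. Minsky, E. Taylor, \emph{Spectral theory, Hausdorff dimension and the topology of hyperbolic 3-manifolds}, J. Geom. Anal. 9 (1999).

\bibitem{dsv} S. Douba, A. Sambarino, F. Vargas Pallete, \emph{On local minimality of Hausdorff dimension for round limit sets}, arXiv:2610.20358.

\bibitem{federer} H. Federer, \emph{Geometric measure theory}, Springer (1969).

\bibitem{kapovich} M. Kapovich, \emph{Homological dimension and critical exponent of Kleinian groups}, Geom. Funct. Anal. 18 (2009).

\bibitem{kk} M. Kapovich, B. Kleiner, \emph{Hyperbolic groups with low-dimensional boundary}, Ann. Sci. \'Ecole Norm. Sup. 33 (2000).

\bibitem{larman} D. G. Larman, \emph{On the Besicovitch dimension of the residual set of arbitrarily packed disks in the plane}, J. London Math. Soc. 42 (1967).

\bibitem{ma} J. Ma, \emph{The universal 2D Menger space as limit sets of higher-dimensional Kleinian groups}, Int. Math. Res. Not. (2026), rnag026.

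\bibitem{mckean} H. P. McKean, \emph{An upper bound to the spectrum of $\Delta$ on a manifold of negative curvature}, J. Differential Geom. 4 (1970).

\bibitem{santalo} L. A. Santal\'o, \emph{Integral geometry and geometric probability}, Addison-Wesley (1976).

\bibitem{sullivan79} D. Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. IH\'ES 50 (1979).

\bibitem{sullivan87} D. Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. 25 (1987).

\bibitem{vlamis} N. G. Vlamis, \emph{Moments of a length function on the boundary of a hyperbolic manifold}, arXiv:1303.6494.

\bibitem{yue} C. Yue, \emph{Dimension and rigidity of quasi-Fuchsian representations}, Ann. of Math. 143 (1996).

\end{thebibliography}

\end{document}
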